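# Herman's conjecture holds at elliptic fixed points and fails at KAM tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Diophantine (or Bruno) elliptic fixed point of a real analytic Hamiltonian flow or symplectic map is accumulated by a set of KAM tori of positive measure. No nondegeneracy is assumed, and the dimension is arbitrary. This was conjectured by Herman in 1998. We also disprove the companion conjecture in which the fixed point is replaced by a KAM torus.

## 1. Introduction

Herman [H] conjectured that every neighbourhood of a Diophantine elliptic fixed point of a real analytic symplectic map contains a set of invariant Lagrangian tori of positive measure. The conjecture is also stated for equilibria of flows. In [EFK2] and [FK] it is stated for tori as well: a KAM torus of an analytic Hamiltonian should be accumulated by a set of KAM tori of positive measure.

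**Previous results.**

- The conjecture holds in two degrees of freedom, by Rüssmann [R].
- Eliasson, Fayad and Krikorian proved it when the Birkhoff normal form is nondegenerate in Rüssmann's sense, for equilibria [EFK1] and for tori [EFK2]. In the degenerate case they found a subvariety foliated by tori. At an equilibrium their tori are in general only complex, so they do not obtain a single real KAM torus.
- There are $C^\infty$ counterexamples [EFK2, FS].
- Garay [G] and Garay–van Straten [GvS] have announced proofs in preprints. For flows with Bruno frequency, [GvS] states the stronger conclusion that the tori have density one. The conjecture has nevertheless continued to be listed as open [BFN, FK, FF]. We have not verified these preprints and use nothing from them.

**Results.** Write $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $|k|=\sum|k_i|$. A *gauge* is a continuous strictly increasing function $\Delta$ on $[1,\infty)$ with
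$$\Delta(K)\ge K,\qquad \int_1^\infty K^{-2}\log\Delta(K)\,dK<\infty .$$
In particular $\log\Delta(K)=o(K)$. Fix a gauge, and call $\omega\in\mathbb R^d$ *admissible* if there are $\kappa,\tau>0$ with
$$|\langle k,\omega\rangle|\ge\kappa\,\Delta(|k|)^{-\tau}\qquad(k\in\mathbb Z^d\setminus\{0\}).\tag{1}$$
For $\Delta(K)=K$, admissible means Diophantine. Every Bruno vector is admissible for some gauge.

A *KAM torus* of a flow is an invariant real analytic Lagrangian torus on which the flow is analytically conjugate to a linear flow with admissible frequency. For a map, we ask for a translation by a vector $\alpha$ with $(2\pi,\alpha)$ admissible.

**Theorem A.**

1. *Let $H=\frac12\sum_j\omega_j(x_j^2+y_j^2)+O(|(x,y)|^3)$ be real analytic near $0\in\mathbb R^{2d}$, with $\omega$ admissible. Then every neighbourhood of $0$ contains a union of KAM tori of positive Lebesgue measure.*
2. *The same holds for a real analytic symplectic germ $f:(\mathbb R^{2d},0)\to(\mathbb R^{2d},0)$, if $Df(0)$ is a product of rotations by angles $\alpha_1,\dots,\alpha_d$ with $(2\pi,\alpha)$ admissible.*

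This follows from a more general statement, whose terms are defined in §2.

**Theorem B.** *Let $T$ be an elliptic torus of a real analytic Hamiltonian, of any dimension $m\ge0$, with twist in the $m$ tangential directions. Then every neighbourhood of $T$ contains a union of KAM tori of positive measure.*

Nothing is assumed about the nonlinear terms in the normal directions. For $m=0$ the twist condition is empty, and we get Theorem A(1). For $m>0$ the condition cannot be dropped in general.

**Theorem C.** *For every $d\ge12$ there is a real analytic Hamiltonian with $d$ degrees of freedom that has a Diophantine KAM torus, but for which the union of all invariant $d$-tori carrying a dense orbit has measure zero.*

We do not prove density one in Theorem A. The example in Theorem C has many resonant invariant tori. It refutes the conjecture as stated in [EFK2, FK], but not a version that allows arbitrary dynamics on the tori.

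**Method.** The Birkhoff normal form does not determine the linear span of the true frequencies. Flat corrections could therefore push almost all of them into resonance, and this is what happens in Theorem C.

At a fixed point we excite the oscillators a few at a time, so that the tangential frequencies are always free parameters. We extend the normal frequencies smoothly to complex values of these parameters. The extension satisfies a Beltrami-type system, from which we derive a unique continuation theorem. It follows that the true frequencies span one fixed subspace, and that this subspace contains the original admissible vector. This yields new admissible tori, from which the argument restarts.

Counterterms go back to Moser [M] and Herman. The use of analyticity in §7 follows [R, EFK1, EFK2]. Uniqueness through complex frequencies was proved for KAM curves of standard-like maps in [CMS]. The use of a conserved action to switch between two resonances in §9 comes from the smooth example in [EFK2].

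## 2. Elliptic tori and the induction

The *model space* of type $(m,n)$, where $m+n=d$, is $\mathbb T^m\times\mathbb R^m\times(\mathbb R^2)^n$, with canonical coordinates $(\theta,r,z)$. Put
$$b_j=\tfrac12|z_j|^2,\qquad I=(r,b),\qquad T_0=\{r=0,\ z=0\}.$$
Give $r$ weight 2 and $z$ weight 1, and write $O_j$ for terms of weight at least $j$. Put
$$\delta_\varepsilon(\theta,r,z)=(\theta,\varepsilon^2r,\varepsilon z),\qquad P^\varepsilon=\varepsilon^{-2}P\circ\delta_\varepsilon .$$
The map $\delta_\varepsilon$ conjugates the flow of $P^\varepsilon$ to that of $P$.

Let $D_s$ be the complex domain $|\operatorname{Im}\theta_i|<s$, $|r_i|<s$, $|z_{j1}\pm iz_{j2}|<s$. Let $\mathcal H_s$ be the space of bounded holomorphic functions on $D_s$, with sup norm $\|\cdot\|_s$.

An *elliptic $m$-torus* of $H$ is a torus $\Phi(T_0)$, given with a real analytic symplectic chart $\Phi$ defined near $T_0$, such that
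$$H\circ\Phi=\text{const}+\langle\omega,I\rangle+O_3,\qquad \omega=(\nu,\beta)\in\mathbb R^m\times\mathbb R^n\ \text{admissible}.$$

The Birkhoff procedure removes the nonresonant terms of weights $3,4,\dots$ by time-one maps of weighted homogeneous Hamiltonians of zero average. It gives a formal series $N(I)=\langle\omega,I\rangle+O(|I|^2)$ and analytic symplectic maps $B_M$ with
$$H\circ\Phi\circ B_M=\text{const}+N_M(I)+O_{2M+1}.$$
Here $N_M$ is the truncation of $N$ at degree $M$. Each $B_M$ fixes $T_0$ pointwise and preserves $dr$ along $T_0$. Moreover $\delta_\varepsilon^{-1}B_M\delta_\varepsilon=\mathrm{id}+O(\varepsilon)$ for $\theta$ in a complex strip and $(r,z)$ bounded.

The torus has *twist* if $\partial_r^2N(0)$ is invertible. In that case $\partial_rN(r,b)=\nu$ has a unique formal solution $r(b)$ with $r(0)=0$. Define
$$R(b)=N(r(b),b)-\langle\omega,(r(b),b)\rangle=O(|b|^2).$$
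Then $\nabla R(b)=\partial_bN(r(b),b)-\beta$. For $M\ge2$, put $u=\partial_rN_M(I)-\nu$. Then $(u,b)$ are analytic coordinates near $I=0$, and for a constant matrix $\Gamma$,
$$\nabla N_M(I)-\omega=\big(u,\ \Gamma u+\nabla R_M(b)\big)+O\big(|u|^2+|u||b|+|b|^M\big).\tag{2}$$

A *family of $m$-tori* consists of the following data:

- an open set $O\subset\mathbb R^m$ and a compact set $A\subset O$ of positive measure;
- a smooth map $\Omega(\nu)=(\nu,\beta(\nu))$ on $O$;
- real analytic symplectic charts $\Phi_\nu$, smooth in $\nu\in O$, such that $\nu\mapsto H\circ\Phi_\nu$ is smooth with values in some $\mathcal H_s$.

We require that for $\nu\in A$ the chart $\Phi_\nu$ defines an elliptic torus of frequency $\Omega(\nu)$, with the same constants in (1). These are the tori of the family. A family of $0$-tori is a single elliptic equilibrium.

**Lemma 1.** *If $\nu_0$ is a density point of $A$, the torus $\Phi_{\nu_0}(T_0)$ has twist. Moreover $(\nu,\theta,z)\mapsto\Phi_\nu(\theta,0,z)$ has invertible differential at $(\nu_0,\theta,0)$.*

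*Proof.* The embeddings $K_\nu=\Phi_\nu|_{T_0}$ satisfy $X_H\circ K_\nu=\partial_\theta K_\nu\cdot\nu$ for $\nu\in A$. At a density point we may differentiate this identity in any direction $v$.

Let $(\theta',r',z')$ be the derivative of $K_\nu$ in the chart $\Phi_{\nu_0}\circ B_2$, and put $\mathcal D=\langle\nu_0,\partial_\theta\rangle$. We obtain
$$\mathcal Dr'=0,\qquad v+\mathcal D\theta'=\partial_r^2N(0)\,r'.$$
So $r'$ is constant, and averaging gives $v=\partial_r^2N(0)r'$. Hence both $\partial_r^2N(0)$ and $v\mapsto r'$ are invertible. The derivatives in $(\theta,z)$ span $\ker dr$, which gives the second claim. ∎

**Proposition 2.** *Every neighbourhood of an elliptic $m$-torus with twist contains a family of $m$-tori. If $R\ne0$, it also contains a family of $m'$-tori for some $m'>m$.*

**Proposition 3.** *Suppose that in a family we have $R=0$ at every density point of $A$. Then every open set containing the tori of the family contains a union of KAM tori of positive measure.*

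*Proof of Theorem B.* Proposition 2 gives a family in the chosen open neighbourhood. By Lemma 1, its tori at density points have twist. If one of them has $R\neq0$, Proposition 2 gives a family of higher dimension in the same neighbourhood. After at most $d$ such steps, Proposition 3 applies. ∎

We prove Proposition 2 in §§4–6 and Proposition 3 in §7.

## 3. A counterterm theorem with free divisors

We treat the reciprocals of the small divisors as independent complex variables. This will show exactly where holomorphic dependence on the frequency fails.

Choose gauges $\Delta_1,\Delta_2$ such that $\Delta^L=O(\Delta_1)$ and $\Delta_1^L=O(\Delta_2)$ for every $L$. They are obtained by raising a gauge to a power that tends to infinity slowly enough. Put
$$\mathcal K=\{k=(k',l)\in\mathbb Z^m\times\mathbb Z^n:\ k\ne0,\ |l|\le2\}.$$
Let $\mathcal M$ be the Banach space of complex sequences $\mu=(\mu_k)_{k\in\mathcal K}$ with norm $\sup|\mu_k|/\Delta_2(|k|)$.

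**Proposition 4.** *Given $s,\varrho>0$, there are $e_*>0$ and bounded holomorphic maps*
$$(P,\mu)\mapsto\Lambda\in\mathbb C^d,\qquad (P,\mu)\mapsto\Psi-\mathrm{id}\in\mathcal H_{s/2}^{2d},$$
*defined for $\|P\|_s<e_*$ and $\|\mu\|<\varrho$. Each $\Psi:D_{s/2}\to D_s$ is a symplectic embedding, and the following hold.*

(a) *If $\mu_k\langle k,\omega\rangle=1$ for all $k\in\mathcal K$, then*
$$\big(\langle\omega+\Lambda,I\rangle+P\big)\circ\Psi=\mathrm{const}+\langle\omega,I\rangle+O_3 .$$

(b) *If $P$ and $\mu$ are real and $\mu_{-k}=-\mu_k$, then $\Lambda$ and $\Psi$ are real.*

(c) *If $P=h(I)$, then $\Lambda=-\nabla h(0)$ and $\Psi=\mathrm{id}$.*

(d) *If $0<\varepsilon\le1$ and both sides are defined, then $\Lambda(P^\varepsilon,\mu)=\Lambda(P,\mu)$.*

*Proof.* Our convention is $\frac d{dt}f\circ\phi_F^t=\{f,F\}\circ\phi^t_F$. Expand $f=\sum f_k$ under the torus action generated by $I$, so that $\{f_k,I\}=ikf_k$.

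Let $\Pi$ be the projection onto weights at most 2. It has norm at most 3 on each $\mathcal H_s$, by Cauchy's estimate for $\varepsilon\mapsto f\circ\delta_\varepsilon$. A function $G$ in its range has modes only in $\mathcal K\cup\{0\}$, and $G_0=\text{const}+\langle[G],I\rangle$ for a vector $[G]\in\mathbb C^d$.

Fix a small $\gamma>0$ depending only on $d$, and then a small $e_0$. Define
$$e_j=e_0^{(3/2)^j},\quad \Delta_2(K_j)=e_j^{-\gamma},\quad \ell_j=|\log e_j|/K_j,\quad s_0=s,\quad s_{j+1}=s_j-10\ell_j .$$
Since $\log\Delta_2(K_j)$ grows geometrically,
$$\sum_j\ell_j=\frac1\gamma\sum_j\int_{K_j}^\infty\frac{\log\Delta_2(K_j)}{K^2}\,dK\le\frac3\gamma\int_{K_0}^\infty\frac{\log\Delta_2(K)}{K^2}\,dK .$$
So $s_j>3s/4$ for all $j$ if $e_0$ is small. Also $\ell_j^{-1}\le K_j\le e_j^{-\gamma}$.

Take $e_*=e_0/3$. Start from $\lambda_0=0$, $\Psi_0=\mathrm{id}$, $P_0=P$. Suppose that on $D_{s_j}$,
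$$\|\Pi P_j\|\le e_j,\qquad \|P_j-P\|+\|\Psi_j-\mathrm{id}\|\le\sum_{i<j}e_i^{1/2}.\tag{3}$$
Put $Q=P_j-\Pi P_j$. On the range of $\Pi$ define
$$LG=-i\sum_{0<|k|\le K_j}\mu_kG_k,\qquad \mathcal NG=\Pi\{Q,LG\}.$$
The operator $\mathcal N$ raises weights, so $\mathcal N^3=0$. For $\lambda'\in\mathbb C^d$ put
$$\tilde P=P_j+\langle\lambda',I\circ\Psi_j\rangle,\qquad G=(1+\mathcal N+\mathcal N^2)\Pi\tilde P,\qquad F=LG .$$
Then $G=\Pi(\tilde P+\{Q,F\})$.

Choose $\lambda'$ so that $[G]=0$. This is a linear system with matrix $\mathrm{Id}+O(e_0^{1/2})$, uniformly in $j$. Indeed, $[G]$ can be computed on $D_{s/4}$, and $L$ is uniformly bounded under a fixed loss of domain because $\log\Delta_2(K)=o(K)$. Thus $\lambda'=O(e_j)$.

With $G^\le=\sum_{|k|\le K_j}G_k$, set
$$\lambda_{j+1}=\lambda_j+\lambda',\qquad\Psi_{j+1}=\Psi_j\circ\phi_F^1,\qquad P_{j+1}=\tilde P\circ\phi_F^1-\int_0^1G^\le\circ\phi_F^t\,dt .$$
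Each application of $L$, and each Cauchy estimate with loss $\ell_j$, costs a factor $O(e_j^{-C\gamma})$, where $C$ depends only on $d$. So $G$, $G^\le$, $F$ and $X_F$ are $O(e_j^{1-C\gamma})$, and the flows are defined on $D_{s_{j+1}}$. By Taylor's formula,
$$P_{j+1}=\tilde P+\{Q,F\}-G^\le+O(e_j^{2-C\gamma}).$$
Hence $\Pi P_{j+1}=G-G^\le+O(e_j^{2-C\gamma})$. The tail $G-G^\le$ is also $O(e_j^{2-C\gamma})$, because $e^{-K_j\ell_j}=e_j$. If $C\gamma<1/4$ and $e_0$ is small, (3) follows for $j+1$.

Every step is holomorphic in $(P,\mu)$, and the convergence is uniform. Let $\Lambda=\lim\lambda_j$ and $\Psi=\lim\Psi_j$.

Under the hypothesis of (a) we have $\{\langle\omega,I\rangle,F\}=\text{const}-G^\le$. By induction,
$$(\langle\omega+\lambda_j,I\rangle+P)\circ\Psi_j=\text{const}+\langle\omega,I\rangle+P_j ,$$
and (a) follows in the limit. Every step preserves reality and commutes with $f\mapsto f^\varepsilon$, which gives (b) and (d). In case (c), the first step has $\lambda'=-\nabla h(0)$ and $F=0$, and it leaves $\Pi P_1=0$. ∎

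**Cut-off divisors.** Given $\kappa,\tau$, put $\rho_k=\kappa_1/\Delta_1(|k|)$, with $\kappa_1$ so small that $2\rho_k\le\kappa\Delta(|k|)^{-\tau}$ for all $k$. Fix an odd function $\psi\in C^\infty(\mathbb C)$, real on $\mathbb R$, with $\psi(w)=1/w$ for $|w|\ge1/2$. For $\omega\in\mathbb C^d$ put
$$\mu_k(\omega)=\rho_k^{-1}\psi\big(\langle k,\omega\rangle/\rho_k\big).$$
We write $O(|k|^{-\infty})$ for a quantity that is $O(|k|^{-L})$ for every $L$. Derivatives of $\mu_k$ of order $j$ are bounded by
$$C_j|k|^j\rho_k^{-j-1}=\Delta_2(|k|)\,O(|k|^{-\infty}).\tag{4}$$
So $\mu:\mathbb C^d\to\mathcal M$ is $C^\infty$, with bounded derivatives. We always take $\varrho=2\sup_\omega\|\mu(\omega)\|$.

## 4. The frequency map on a face

Fix an elliptic $m$-torus with twist and frequency $\omega_0$. Choose the $\rho_k$ using the constants of $\omega_0$. We prove both assertions of Proposition 2 together.

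### Choice of the face

For the first assertion we may assume $m\ge1$. We put $S=\emptyset$ and $q=1$, and let $R^0$ be the quadratic part of $R$.

For the second, let $R^0\neq0$ be the lowest homogeneous part of $R$, of degree $q+1\ge2$. Let $S\subset\{1,\dots,n\}$ be minimal such that $h=R^0|_{\mathbb R^S}\ne0$. Every monomial of $h$ then involves all the variables in $S$.

Let $cb^\alpha$ be the lexicographically leading monomial of $h$. The coefficient of $b^{|S|\alpha}$ in $\det(b_ib_j\partial_i\partial_jh)$ is
$$c^{|S|}\det(\alpha_i\alpha_j-\delta_{ij}\alpha_i)=(-c)^{|S|}(1-|\alpha|)\prod_i\alpha_i\ne0 .$$
So there is $\eta_*\in(0,\infty)^S$ with $\det h''(\eta_*)\ne0$.

Put $m'=m+|S|$ and $n'=d-m'$. Order the actions so that $(r,b_S)$ come first. We apply §3 to the model space of type $(m',n')$.

### The frequency equation

Take $M=q+2$, and work in a chart where $H=N_M+O_{2M+1}$. Let $\Xi_a$ be the chart obtained by introducing symplectic polar coordinates in the planes $z_j$, $j\in S$, and moving the origin of the actions $(r,b_S)$ to $a$. Put
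$$P_a=(H-\langle\omega_0,I\rangle)\circ\Xi_a .$$

Let $t>0$ be small, and let $(\xi,\eta)$ lie in a small complex ball about $(0,\eta_*)$. Define $a$ in the coordinates of (2) by
$$u=t^q\xi,\qquad b_S=t\eta,\qquad b_j=0\quad(j\notin S).$$
For a fixed small $s$ we have $\|P_a^{\sqrt t}\|_s=O(t)$. The remainder $O_{2M+1}$ contributes $O(t^{q+1})$ to this function. By Proposition 4(c), Cauchy's estimate in $P$, and (2),
$$F_t(\xi,\eta,\mu):=-t^{-q}\Lambda(P_a^{\sqrt t},\mu)=F_0(\xi,\eta)+O(t),\qquad F_0=\big(\xi,\ \Gamma\xi+\nabla R^0(\eta,0)\big).$$
The map $F_t$ is holomorphic, so on smaller domains the error is $O(t)$ with all derivatives.

By the choice of $\eta_*$, the first $m'$ components of $F_0$ form a local biholomorphism at $(0,\eta_*)$. Let $x_*\in\mathbb R^{m'}$ be their value there. For $(x,y)\in\mathbb C^{m'}\times\mathbb C^{n'}$, consider the equation
$$(x,y)=F_t\big(\xi,\eta,\mu(\Omega)\big),\qquad\Omega=\omega_0+t^q(x,y).\tag{5}$$
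It says that $\Omega+\Lambda=\omega_0$.

The implicit function theorem gives a locally unique smooth solution $(\xi,\eta,y)$ as a function of $x$. It is defined on a fixed convex neighbourhood of a closed cube
$$\mathcal Q=\{|\operatorname{Re}(x_i-x_{*i})|\le c,\ |\operatorname{Im}x_i|\le c\}.$$
Its derivatives of each order are bounded uniformly in $t$, and it is real for real $x$. We write $\Omega=\Omega_t(x)$. Proposition 4(d) and local uniqueness give
$$\Omega_t(x)=\Omega_{t'}(x')\quad\text{if }x,x'\in\mathcal Q,\ \ t^qx=t'^qx',\ \text{ and }t'/t\text{ is close to }1.\tag{6}$$

Call $k\in\mathcal K$ *active* at $x$ if $|\langle k,\Omega(x)\rangle|<\rho_k$. For real $x$, define the symplectic chart
$$\Phi_x=\Xi_a\circ\delta_{\sqrt t}\circ\Psi\big(P_a^{\sqrt t},\mu(\Omega(x))\big)\circ\delta_{\sqrt t}^{-1}.$$
It depends smoothly on $x$. By Proposition 4(a),
$$H\circ\Phi_x=\text{const}+\langle\Omega(x),I\rangle+O_3\quad\text{if no }k\text{ is active at }x.\tag{7}$$

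It remains to show that $\Omega(x)$ is admissible for a set of such $x$ of positive measure. This involves all $k\in\mathbb Z^d$, not only those in $\mathcal K$.

### The $\bar\partial$-equation

For $k=(k',l)\in\mathcal K$ put
$$h_k(x)=t^{-q}\langle k,\Omega(x)\rangle=t^{-q}\langle k,\omega_0\rangle+\langle k',x\rangle+\langle l,y(x)\rangle,$$
$$\chi_k=\rho_k^{-2}(\bar\partial\psi)\big(\langle k,\Omega\rangle/\rho_k\big).$$
The function $\chi_k$ vanishes near every point at which $k$ is inactive.

**Lemma 5.** *Let $\partial=\partial/\partial x_i$ and $\bar\partial=\partial/\partial\bar x_i$. Then*
$$\bar\partial y=\mathcal L(x)\big[(\chi_k\,\overline{\partial h_k})_{k\in\mathcal K}\big],\tag{8}$$
*where the linear maps $\mathcal L(x):\mathcal M\to\mathbb C^{n'}$ are smooth in $x$ and are $O(t)$ with all derivatives.*

*If no $k$ with $|k|<K$ is active at $x$, then $\bar\partial y$ and its derivatives are $O(K^{-\infty})$ at $x$, uniformly in $t$. If no $k$ is active at $x$, they all vanish at $x$.*

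*Proof.* We have
$$\bar\partial(\mu_k\circ\Omega)=t^q\rho_k^{-2}(\partial\psi)\big(\langle k,\Omega\rangle/\rho_k\big)\langle l,\bar\partial y\rangle+t^q\chi_k\overline{\partial h_k}.$$
Apply $\bar\partial$ to (5), and use that $F_t$ is holomorphic. This gives a linear system for $\bar\partial(\xi,\eta,y)$ with right-hand side $t^q\partial_\mu F_t[(\chi_k\overline{\partial h_k})_k]$. Its matrix is $O(t)$-close to that of the invertible map
$$(\dot\xi,\dot\eta,\dot y)\mapsto(0,\dot y)-DF_0(\dot\xi,\dot\eta).$$
Since $\partial_\mu F_t=O(t)$, solving the system gives (8). The other claims follow from (8) and the bound (4). ∎

## 5. Unique continuation across the resonances

Define $K_t$ by $\Delta(K_t)^{\tau+2}=t^{-q}$. Then $K_t\to\infty$ as $t\to0$. Throughout, $t$ is sufficiently small.

If $|k|\le K_t$, then $|\langle k,\Omega-\omega_0\rangle|\le C\Delta(K_t)^{-\tau-1}$, so $k$ is never active.

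For $|k|>K_t$, put $\sigma_k=|k|^{-d-1}$. If such a $k$ is active, then
$$|h_k|<t^{-q}\rho_k\le\Delta(|k|)^{\tau+2}\rho_k=O(|k|^{-\infty}).\tag{9}$$
In particular $|h_k|<\sigma_k^{10}/2$.

Call $x$ *safe* if $|h_k(x)|\ge\sigma_k^{10}$ for all $k\in\mathcal K$ with $|k|>K_t$. Safe points form a closed set, and no $k$ is active at a safe point.

Write $x=(\zeta,\hat x)$. We keep $\hat x=(x_2,\dots,x_{m'})$ real and let $\zeta$ range over the corresponding closed square $\Sigma\subset\mathbb C$. Everything below applies equally to the other coordinates.

Since $y$ is uniformly Lipschitz and real on real points, there is $C_0$, independent of $t$, with the following properties:
$$\begin{aligned}|k_i|\ge C_0&\ \Longrightarrow\ |h_k(x+we_i)-h_k(x)|\ge|w|\qquad(i\le m'),\\ |k_1|\ge C_0&\ \Longrightarrow\ |\operatorname{Im}h_k(\zeta,\hat x)|\ge|\operatorname{Im}\zeta| .\end{aligned}\tag{10}$$

**Lemma 6.** *For $\hat x$ outside a set of measure $O(1/K_t)$, the unsafe points of $\Sigma$ are covered by discs whose radii have sum $O(1/K_t)$.*

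*Proof.* For $|k|>K_t$, let $Y_k\subset\Sigma$ be the set where $|h_k|<\sigma_k^{10}$ and no mode of smaller norm is active. Every unsafe point lies in some $Y_k$, as one sees by taking a violating $k$ of least norm.

Write $\sigma=\sigma_k$. Since $\sum_{|k|>K_t}\sigma_k=O(1/K_t)$, it suffices to cover $Y_k$ by discs of total radius $O(\sigma)$, for $\hat x$ outside a set of measure $O(\sigma)$.

If $|k_1|\ge C_0$, one disc suffices, by (10). Otherwise, since $|k|$ is large, $|k_i|\ge C_0$ for some $2\le i\le m'$. Cover $\Sigma$ by $O(\sigma^{-2})$ discs $D(\zeta_a,\sigma)$ with centres in $\Sigma$. By (10), after excluding a set of $\hat x$ of measure $O(\sigma)$, we have $|h_k(\zeta_a)|\ge\sigma^3$ at every centre.

Suppose that $D(\zeta_a,\sigma)$ contains a point $\zeta_*\in Y_k$. By Lemma 5, the nonholomorphic Taylor coefficients of $h_k$ at $\zeta_*$ of order at most 9 are $O(\sigma^{10})$. So on this disc
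$$h_k=p+O(\sigma^{10}),$$
where $p$ is a holomorphic polynomial of degree at most 9 with uniformly bounded coefficients.

We have $|p(\zeta_a)|\ge\sigma^3/2$. By Jensen's formula on $D(\zeta_a,1)$, the polynomial $p$ has at most three zeros in $D(\zeta_a,2\sigma)$. If $\zeta\in D(\zeta_a,\sigma)$ is at distance at least $\sigma^3$ from these zeros, then
$$|p(\zeta)|=|p(\zeta_a)|\prod_{p(w)=0}\frac{|\zeta-w|}{|\zeta_a-w|}\ge2^{-10}\sigma^9 ,$$
and so $\zeta\notin Y_k$. Thus $O(\sigma^{-2})$ discs of radius $\sigma^3$ cover $Y_k$. ∎

A *cone* at $\zeta$ in the direction $v$ will mean an open isosceles triangle with apex $\zeta$ and axis pointing in the direction $v$.

**Lemma 7.** *Let $U$ be a smooth $\mathbb C^N$-valued function on an open subset of $\mathbb C$, and fix a direction $v$. Let $Z$ be the set of zeros of $U$ that have a cone in the direction $v$ on which $U\not\equiv0$ and $|\bar\partial U|\le C|U|$ for some $C$. Then almost every line parallel to $v$ misses $Z$.*

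*Proof.* We first recall Carleman's similarity principle. If $|\bar\partial U|\le C|U|$ on an open set $O$, then $\bar\partial U=BU$ there, for a bounded measurable matrix $B$. Extend $B$ by zero. If $O$ has small diameter, the equation $\Theta=\mathrm{Id}+\frac1{\pi\zeta}*(B\Theta)$ has a continuous solution close to $\mathrm{Id}$, by contraction. Then $\Theta^{-1}U$ is holomorphic in $O$. In particular, on a connected open set where the inequality holds, either $U\equiv0$ or its zeros are isolated.

Assume $v=i$. By the last remark, the cones in the definition of $Z$ may be shrunk. So $Z$ is a countable union of sets $Z'$ of the following kind. For some integer $j$, every $\zeta\in Z'$ admits the cone
$$\zeta+\{w:\ j|\operatorname{Re}w|<\operatorname{Im}w<1/j\},$$
with $C=j$. Moreover $Z'\subset D(\zeta_0,\epsilon)$, where $\zeta_0\in Z'$ and $\epsilon$ is as small as we wish in terms of $j$.

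Put $\varphi(w)=\inf_{\zeta\in Z'}(\operatorname{Im}\zeta+j|w-\operatorname{Re}\zeta|)$ for real $w$, and let
$$O=\{\zeta:\ |\operatorname{Re}(\zeta-\zeta_0)|<\epsilon,\ \ \varphi(\operatorname{Re}\zeta)<\operatorname{Im}\zeta<\operatorname{Im}\zeta_0+2j\epsilon\}.$$
The function $\varphi$ is Lipschitz, so $O$ is a Jordan domain with rectifiable boundary. It lies in the union of the cones, and $Z'\subset\overline O$.

Some component of $\Theta^{-1}U$ is a nonzero holomorphic function on $O$, continuous on $\overline O$. It has countably many zeros in $O$. Its zeros on $\partial O$ have length zero, by the boundary uniqueness theorem of F. and M. Riesz and Privalov [D, Ch. 10]. Hence $Z'$ projects to a null set. ∎

Fix $\hat x$ as in Lemma 6. A *safe segment* is a horizontal or vertical segment that joins opposite sides of $\Sigma$ and consists of safe points. We measure sets of segments by Lebesgue measure in the transverse coordinate. In each direction, all segments outside a set of measure $O(1/K_t)$ are safe.

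The next lemma is the central step. Resonances accumulate on the sets $\{\operatorname{Im}h_k=0\}$, and we have no a priori control of these sets when $y$ is nearly constant.

**Lemma 8.** *Almost every safe segment has the following property. Each of its points has cones, in both directions along the segment, on which no $k$ is active.*

*Proof.* Define the *class* of $k=(k',l)$ to be $j=(k_1,l)$, and put
$$g_j(\zeta)=k_1\zeta+\langle l,y(\zeta,\hat x)\rangle .$$
Since $\hat x$ is real, $h_k-g_j$ is a real constant.

Let $\mathcal J$ be the set of classes with $|k_1|<C_0$. It is finite and independent of $t$. For $J\subset\mathcal J$ let
$$Z_J=\{\zeta\in\Sigma:\ \partial g_j(\zeta)=0\text{ for all }j\in J\}.$$
Choose $J$ maximal such that the safe segments meeting $Z_J$ have positive measure. This is possible because $Z_\emptyset=\Sigma$.

Discard the following null sets of safe segments:

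- those meeting $Z_{J'}$ for some $J'\supsetneq J$;
- the segment on the real axis;
- those tangent somewhere to one of the smooth curves $\{\operatorname{Im}g_j=0,\ d\operatorname{Im}g_j\ne0\}$, $j\in\mathcal J$.

The last set is null by Sard's theorem. Let $\zeta_0\in Z_J$ lie on a remaining segment.

*Step 1: modes whose class is not in $J$.* For $j\in\mathcal J\setminus J$ we have $\partial g_j(\zeta_0)\neq0$, and $\bar\partial g_j(\zeta_0)=0$ by Lemma 5. Hence $d\operatorname{Im}g_j(\zeta_0)\ne0$. So either $\operatorname{Im}g_j(\zeta_0)\neq0$, or the derivative of $\operatorname{Im}g_j$ along the segment is nonzero at $\zeta_0$. The same alternative holds for the function $\operatorname{Im}\zeta$.

Together with (10), this gives two opposite cones at $\zeta_0$ along the segment, and a constant $c>0$, such that on these cones
$$|\operatorname{Im}h_k(\zeta)|\ge c|\zeta-\zeta_0|$$
for every $k$ whose class is not in $J$. If such a $k$ is active at a point $\zeta$ of the cones, then
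$$\sigma_k^{10}\le|h_k(\zeta_0)|\le|h_k(\zeta)|+C|k||\zeta-\zeta_0|\le(1+C|k|/c)\,|h_k(\zeta)| .$$
By (9), this is possible for only finitely many $k$. Each of them is inactive near $\zeta_0$. After shortening the cones, no mode with class outside $J$ is active on them.

*Step 2: modes whose class is in $J$.* Put $g=(g_j)_{j\in J}$ and $U=\partial g$. On the cones, group the terms of (8) by class. This gives
$$\bar\partial g=E\,\overline U,$$
where $E$ is a smooth matrix of size $O(t)$. Applying $\partial$, we get
$$\bar\partial U=(\partial E)\overline U+E\,\overline{\bar\partial U}.$$
Since $\|E\|\le1/2$, it follows that $|\bar\partial U|\le C|U|$ on the cones.

Apply Lemma 7 in the four coordinate directions, and discard a further null set of segments. Then $U\equiv0$ on both cones, for every point $\zeta_0\in Z_J$ on a remaining segment. Hence $\bar\partial g=0$ there as well, and $g$ is constant on the cones. A mode with class in $J$ therefore has $h_k=h_k(\zeta_0)$ on the cones, and it too is inactive.

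*Step 3: propagation.* By Step 2, $Z_J$ meets each remaining segment in a relatively open and closed set. So each remaining segment that meets $Z_J$ is contained in it. There is at least one such segment.

All perpendicular segments meet this one, so almost all perpendicular safe segments lie in $Z_J$. Repeating the argument with one of them, we see that almost all safe segments in both directions lie in $Z_J$. Steps 1 and 2 therefore apply at all their points. ∎

## 6. The span of the frequencies

For $\alpha\in\mathbb N^{m'}$, including $\alpha=0$, let $v_\alpha=\partial^\alpha_{\operatorname{Re}x}\Omega$. Let $V(x)\subset\mathbb C^d$ be the complex span of all the $v_\alpha(x)$. For real $x$, it is the complexification of a real subspace $W(x)$, which is a Borel function of $x$.

**Lemma 9.** *There is a subspace $W\subset\mathbb R^d$ containing $\omega_0$ such that, for all small $t$, we have $W(x)=W$ on $\mathcal Q\cap\mathbb R^{m'}$ outside a set of measure $O(1/K_t)$.*

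*Proof.* Fix $t$, and fix $\hat x$ as in Lemma 6. Let $f(\zeta)$ be a minor of the matrix with columns $v_\alpha(\zeta,\hat x)$. By Lemma 5, $f$ is holomorphic on the cones of Lemma 8.

By Lemma 7, the zero set of $f$ is relatively open and closed in almost every safe segment. As in Step 3 above, there are then two possibilities. Either $f$ vanishes identically on almost every safe segment, or it vanishes nowhere on almost every safe segment.

There are countably many minors. Take one of the second kind of largest size. Its columns form a basis of $V$ at every point of almost every safe segment.

By Lemma 5, the derivative of $v_\alpha$ along a safe segment is $v_{\alpha+e_1}$ or $iv_{\alpha+e_1}$, which lies in $V$. So $V$ is constant along almost every safe segment. Horizontal and vertical segments cross, so the constant is the same for almost all of them.

Each vertical segment contains a real point. Hence $W(x_1,\hat x)$ takes a single value for real $x_1$ outside a set of measure $O(1/K_t)$.

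Now choose $x$ uniformly at random in the real cube. We have shown that resampling one coordinate changes $W(x)$ with probability $O(1/K_t)$. Resampling all coordinates in turn, we see that two independent points give the same subspace with probability $1-O(1/K_t)$. By Fubini's theorem there is a subspace $W_t$ such that $W(x)=W_t$ outside a set of measure $O(1/K_t)$.

The span of the derivatives is unchanged when $x$ is rescaled. So by (6), $W_t$ is locally constant in $t$, and hence equal to a fixed $W$ for all small $t$. Finally, $W$ contains vectors $\Omega_t(x)=\omega_0+O(t^q)$ for arbitrarily small $t$. Therefore $\omega_0\in W$. ∎

*Proof of Proposition 2.* Fix a small $t$. By Lemmas 6 and 9, the set $A_0$ of real safe points with $W(x)=W$ has positive measure. Let $x_0\in A_0$ be a density point in the interior of the real cube.

Finitely many derivatives of $\Omega$ at $x_0$ span $W$. By compactness there are $p\ge1$, $c>0$ and a ball $B$ centred at $x_0$ with the following property. For each unit vector $w\in W$, some directional derivative of $\langle w,\Omega\rangle$ of order at most $p$ has modulus at least $c$ throughout $B$.

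Recall that if $|f^{(j)}|\ge c$ on an interval, with $j\ge1$, then $\{|f|<\epsilon\}$ has measure at most $C_j(\epsilon/c)^{1/j}$. By Fubini's theorem, uniformly in $w$,
$$\operatorname{Leb}\{x\in B:|\langle w,\Omega(x)\rangle|<\epsilon\}\le C\epsilon^{1/p}.\tag{11}$$

Let $\pi$ be the orthogonal projection onto $W$. Since $\omega_0\in W$, every $k\in\mathbb Z^d\setminus\{0\}$ satisfies
$$|\pi k|\ge|\langle k,\omega_0\rangle|/|\omega_0|\ge c\,\Delta(|k|)^{-\tau}.$$
For $x\in A_0$ we have $\langle k,\Omega(x)\rangle=\langle\pi k,\Omega(x)\rangle$. Apply (11) with $w=\pi k/|\pi k|$ and $\epsilon=\epsilon_0|k|^{-p(d+1)}$, and sum over $k$. For small $\epsilon_0$, we obtain a compact subset of $A_0\cap B$ of positive measure on which
$$|\langle k,\Omega(x)\rangle|\ge c\,\epsilon_0\,\Delta(|k|)^{-\tau-p(d+1)}\qquad\text{for all }k\ne0 .$$

Reparametrize by the first $m'$ components of $\Omega$, which are affine in $x$. By (7), the charts $\Phi_x$ form a family of $m'$-tori. These tori lie within $O(\sqrt t)$ of the original one. ∎

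## 7. Proof of Proposition 3

Let $\nu_0$ be a density point of $A$. Write $N_\nu$ for the normal form at $\nu\in A$. Put $b_*=(1,\dots,1)$. By Lemma 1 there is $c_*=(r_*,b_*)$ such that the first $m$ components of $N''_{\nu_0}(0)c_*$ vanish.

Put $P_\nu=(1-\Pi)(H\circ\Phi_\nu)$. Let $\Xi_c$ be the chart given by polar coordinates in all the planes $z_j$, with the origin of the actions at $c=(r,b)$. For small $s$, the function $P_\nu^\varepsilon\circ\Xi_c$ belongs to the space $\mathcal H_s$ of type $(d,0)$. It is smooth in $\nu$, holomorphic in $(\varepsilon,c)$ near $(0,c_*)$, and zero at $\varepsilon=0$.

Apply Proposition 4 to it, with $\mu=\mu(\Omega(\nu))$ and with the $\rho_k$ chosen using the constants of the family. We obtain $\lambda(\nu,\varepsilon,c)$ and $\Psi=\mathrm{id}+O(\varepsilon)$, with the same regularity in the parameters. For $\nu\in A$ and real $\varepsilon,c$, the map
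$$\phi\mapsto\Xi_c\circ\Psi(\phi,0)$$
parametrizes a KAM torus of frequency $\Omega(\nu)$ for the Hamiltonian $\langle\Omega(\nu)+\lambda,I\rangle+P_\nu^\varepsilon$.

**Comparison with the normal form.** Fix $\nu\in A$ and $M\ge2$, and put $e=\varepsilon|\lambda|+\varepsilon^{2M-1}$ for $\varepsilon>0$. After the change of variables $\delta_\varepsilon^{-1}B_M\delta_\varepsilon=\mathrm{id}+O(\varepsilon)$, this Hamiltonian becomes
$$\varepsilon^{-2}N_{\nu,M}(\varepsilon^2I)+\langle\lambda,I\rangle+O(e)$$
on a fixed complex neighbourhood of the torus.

Along the torus $\dot I=O(e)$, on a complex strip in $\phi$. By (1), it follows that $I=\bar I+O(e)$, where the mean value satisfies $\bar I=c+O(\varepsilon)$. Averaging the equations for the angles gives
$$\lambda+\nabla N_{\nu,M}(\varepsilon^2\bar I)-\Omega(\nu)=O\big(\varepsilon|\lambda|+\varepsilon^{2M-1}\big),\tag{12}$$
uniformly in $c$. In particular,
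$$\lambda=-\varepsilon^2N''_\nu(0)c+O(\varepsilon^3)\qquad(\nu\in A).$$

**Vanishing of the counterterm.** The function $\hat\lambda=\varepsilon^{-2}(\lambda-\varepsilon\,\partial_\varepsilon\lambda|_{\varepsilon=0})$ is smooth, and analytic in $(\varepsilon,c)$. It equals $\varepsilon^{-2}\lambda$ for $\nu\in A$.

By twist and the implicit function theorem, its first $m$ components vanish on a graph $r=r(\nu,\varepsilon,b)$ over a product neighbourhood of $(\nu_0,0,b_*)$. This graph is smooth, and analytic in $(\varepsilon,b)$. From now on $c$ lies on it.

Let $\nu$ be a density point of $A$ in this neighbourhood. The first $m$ components of (12) show that $u=O(e)$, in the notation of (2). Since $R=0$, formula (2) gives
$$\nabla N_{\nu,M}(\varepsilon^2\bar I)-\Omega(\nu)=O(e).$$
By (12) again, $|\lambda|\le C\varepsilon|\lambda|+C\varepsilon^{2M-1}$. This holds for every $M$, and $\lambda$ is analytic in $\varepsilon$. Hence $\lambda\equiv0$.

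**Measure.** Fix a small $\varepsilon>0$ and put
$$\mathcal T(\nu,\phi,b)=\Phi_\nu\circ\delta_\varepsilon\circ\Xi_c\circ\Psi(\phi,0).$$
For almost every $\nu\in A$ near $\nu_0$, and every $b$ near $b_*$, this parametrizes a KAM torus of $H$ close to $\Phi_{\nu_0}(T_0)$.

Write $\phi=(\theta,\varphi)$, and let $z(\varphi,b)$ denote polar coordinates. With errors in the $C^1$ sense,
$$\mathcal T=\Phi_\nu\big(\theta+O(\varepsilon),\ O(\varepsilon^2),\ \varepsilon z(\varphi,b)+O(\varepsilon^2)\big).$$
Divide the $(\varphi,b)$-columns of its Jacobian matrix by $\varepsilon$, and subtract from them bounded combinations of the $\theta$-columns. At $\nu=\nu_0$ this gives
$$|\det D\mathcal T|=\varepsilon^{2n}\Big(\big|\det(\partial_\nu\Phi,\partial_\theta\Phi,\partial_z\Phi)\big|+O(\varepsilon)\Big).$$
This is nonzero by Lemma 1. So $\mathcal T$ is a local diffeomorphism there, and the KAM tori cover a set of positive measure. ∎

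This completes the proofs of Theorem B and Theorem A(1).

## 8. Maps: proof of Theorem A(2)

Glue a neighbourhood of $[0,2\pi]\times\{0\}$ in $\mathbb R\times\mathbb R\times\mathbb R^{2d}$ by
$$(\theta+2\pi,r,z)\sim(\theta,r,f(z)).$$
This gives a germ of real analytic symplectic manifold along a closed orbit $\gamma$ of $H_0=r$. The return map to $\{\theta=0\}$ is $(r,z)\mapsto(r,f(z))$.

Put $\beta=\alpha/2\pi$. Rotating the $z_j$-frames uniformly with $\theta$ gives an analytic symplectic frame along $\gamma$. In this frame the linearized flow is that of $r+\langle\beta,b\rangle$.

The manifold has an analytic Riemannian metric, by the Morrey–Grauert embedding theorem [Gr]. Its exponential map gives analytic tubular coordinates tangent to this frame. Moser's deformation argument preserves analyticity, and makes these coordinates symplectic without changing their differential along $\gamma$. In the resulting chart $\Phi$, the orbit and its linearized flow are those of $r+\langle\beta,b\rangle$. Hence
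$$H_0\circ\Phi=r+\langle\beta,b\rangle+O_3 .$$

Let $H=H_0+H_0^2/2$. The translations $r\mapsto r+e$ of the glued manifold are symplectic. They carry $\Phi$ to a family of $1$-tori of $H$ with frequencies $(1+e)(1,\beta)$. By Lemma 1, $\gamma$ has twist. Theorem B gives a union of KAM tori of $H$ of positive measure, arbitrarily close to $\gamma$.

Each of these tori lies in a level set of $H_0$, so it is also a KAM torus of $H_0$. In §§4 and 7, the old angles restricted to a new torus are close to its first angles. So on each final torus, $\theta$ is homotopic to the first linearizing angle $\phi_1$.

Both $\theta$ and $\phi_1$ advance at constant speed under the flow of $H_0$, and this flow is minimal on the torus. Hence $\theta-\phi_1$ is constant, and the frequency has the form $(1,\beta')$.

The section $\{\theta=0\}$ of the torus therefore projects to a KAM torus of $f$, with translation vector $2\pi\beta'$. By Fubini's theorem, these projections cover a set of positive measure in $\mathbb R^{2d}$. ∎

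## 9. Proof of Theorem C

We use small divisors whose zeros are close to the real axis but not on it. Series of simple fractions with such denominators can represent bump functions. This is the failure of quasi-analyticity familiar from the series of Wolff and Denjoy.

Put
$$\xi=(1,2^{1/4},2^{1/2},2^{3/4}),\qquad\omega(s)=\big(\xi,\ (s+2^{1/8})\xi\big)\in\mathbb R^8 .$$
The entries of $\omega(0)$ form a basis of a number field, so $\omega(0)$ is Diophantine. Likewise $|\langle k,\xi\rangle|\ge c|k|^{-3}$ for $k\in\mathbb Z^4\setminus\{0\}$. By the Borel–Cantelli lemma, $\omega(s)$ is Diophantine for almost every $s$.

Choose $\beta_0,\alpha_1,\alpha_2$ such that $(\omega(0),\alpha_1,\alpha_2,\beta_0)$ is Diophantine. Put
$$\beta(s)=\beta_0+s^2,\qquad D_k(s)=\beta(s)-\langle k,\omega(s)\rangle\quad(k\in\mathbb Z^8).$$

By the inhomogeneous transference theorem [C, Ch. V], the bound on $\xi$ implies that the numbers $\langle k,\xi\rangle$ with $|k|\le K$ are $O(K^{-3})$-dense in any fixed bounded interval. Apply this to the linear coefficient of $D_k$, and then to the constant one. We find:

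> $(*)$ Every monic real quadratic with coefficients in a fixed bounded set is within $O(K^{-3})$ of some $D_k$ with $|k|\le K$.

Define
$$E_n=\{k:\ |k|\le n^{9/10},\ \ |D_k|\ge n^{-3}\text{ on }[-1,1]\}.$$
For $k\in E=\bigcup_nE_n$, let $n(k)$ be the least $n$ with $k\in E_n$. Let $\mathcal G$ be the Banach space of real functions $g$ on $\mathbb R$ whose Fourier transform satisfies $\sup_u|\hat g(u)|\exp(|u|^{9/10})<\infty$.

**Lemma 10.** *Every $g\in\mathcal G$ can be written on $[-1,1]$ as*
$$g(s)=\sum_{k\in E}\frac{c_k(s)}{D_k(s)},$$
*where the $c_k$ are real polynomials of degree at most one, with coefficients $O(2^{-n(k)})$.*

*Proof.* Let $U_n$ be the closed rectangle $|\operatorname{Re}s|\le1+n^{-1/4}$, $|\operatorname{Im}s|\le n^{-1/4}$. The distance from $U_{n+1}$ to $\partial U_n$ is at least $cn^{-5/4}$.

Let $h$ be holomorphic near $U_n$, real on the real axis, and bounded by 1 on $U_n$. Pairing conjugate points in Cauchy's formula gives
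$$h(s)=\int_{\partial U_n\cap\{\operatorname{Im}w>0\}}\frac{A_w(s)}{Q_w(s)}\,|dw|,\qquad Q_w(s)=(s-w)(s-\bar w).$$
Here $A_w$ is real, of degree at most one, with bounded coefficients. For $s\in U_{n+1}$ we have
$$|Q_w(s)|\ge cn^{-5/2},\qquad\int|A_w(s)/Q_w(s)|\,|dw|\le C\log n .$$

Using $(*)$ with $K=n^{9/10}$, replace $Q_w$ by some $D_{k(w)}$, with $k(w)$ measurable in $w$. The relative error on $U_{n+1}$ is $O(n^{5/2-27/10})=O(n^{-1/5})$.

So for $n\ge n_0$ we have $k(w)\in E_n$, and we obtain a finite sum $\sum_{k\in E_n}c_{n,k}/D_k$ with uniformly bounded numerators. Its difference from $h$ is holomorphic near $U_{n+1}$, and is bounded on $U_{n+1}$ by $Cn^{-1/5}\log n\le1/4$.

Cut the Fourier integral of $g$ at $|u|=n^{6/5}$ for $n\ge n_0$. This writes $g=\sum_{n\ge n_0}g_n$, with $g_n$ real and entire, and
$$\sup_{U_n}|g_n|\le Cn^{6/5}\exp\big(n^{19/20}-(n-1)^{27/25}\big)=O(2^{-n}).$$
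Apply the approximation successively to $h_n$, defined as $g_n$ plus the error left by the previous step. By induction, $\sup_{U_n}|h_n|=O(2^{-n})$. The resulting double series converges absolutely to $g$ on $[-1,1]$, since $|E_n|$ grows polynomially. Grouping its terms by $k$ proves the lemma. ∎

**The target frequencies.** The space $\mathcal G$ contains all compactly supported Gevrey functions of order less than $10/9$, and hence cut-off functions. Choose $\chi\in\mathcal G$ equal to 1 on $[-1,1]$. For $i\ge0$, choose $\chi_i\in\mathcal G$ equal to 1 on $\{2^{-i-1}\le|s|\le2^{-i}\}$. We arrange that the supports of the $\chi_i$ avoid $0$, and are disjoint for indices of equal parity. Put
$$g^{(j)}=\alpha_j\chi+\sum_{i\equiv j\ (\mathrm{mod}\ 2)}\epsilon_i\chi_i\qquad(j=1,2).$$
Choose the $\epsilon_i$ so that $\alpha_j+\epsilon_i\in\mathbb Q$, and so small that both series converge in $\mathcal G$. Then $g^{(j)}(0)=\alpha_j$. For every $s$ with $0<|s|<1$, at least one of $g^{(1)}(s)$, $g^{(2)}(s)$ is rational.

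**The Hamiltonian.** Take canonical pairs
$$(\vartheta,s)\in\mathbb T\times(-1,1),\qquad(\theta,r)\in\mathbb T^8\times\mathbb R^8,\qquad(\varphi,J)\in\mathbb T^2\times\mathbb R^2,$$
with $J$ small. Add an oscillator $z\in\mathbb C$ with $\dot z=i\,\partial H/\partial\bar z$. This makes 12 degrees of freedom.

Let $c_k^{(j)}$ be the numerators that Lemma 10 gives for $g^{(j)}$. Define
$$a_k(s,J)=\big(2^{-n(k)}-J_1c^{(1)}_k(s)-J_2c^{(2)}_k(s)\big)^{1/2},\qquad f=\sum_{k\in E}a_k\,e^{i\langle k,\theta\rangle},$$
$$H=\gamma s+\langle\omega(s),r\rangle+\beta(s)|z|^2+2\operatorname{Re}(f\bar z),$$
where the constant $\gamma$ is chosen below.

The $a_k$ are holomorphic and $O(2^{-n(k)/2})$ for complex $|s|<1$ and $J$ in a fixed small complex ball. Since $|k|\le n(k)^{9/10}$, the series converges on every complex strip in $\theta$. So $H$ is real analytic.

**Its dynamics.** Put
$$w=-\sum_{k\in E}\frac{a_k}{D_k(s)}\,e^{i\langle k,\theta\rangle}.$$
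Since $|D_k|\ge n(k)^{-3}$, this function is smooth for real $s$. It is analytic in $(\theta,J)$, as are its $s$-derivatives. It satisfies $\langle\omega(s),\partial_\theta w\rangle=i(\beta w+f)$.

The time-one map $\phi$ of the Hamiltonian $2\operatorname{Im}(w\bar z)$ fixes $\theta$, $s$ and $J$. It acts on $z$ and $r$ by
$$z\mapsto z+w,\qquad r\mapsto r-2\operatorname{Im}\big(\partial_\theta w\,(\bar z+\bar w/2)\big).$$
Substitution gives
$$H\circ\phi=\gamma s+\langle\omega(s),r\rangle+\beta(s)|z|^2+\operatorname{Re}(f\bar w).$$
The mean of the last term over $\theta$ is
$$-\sum_k\frac{a_k^2}{D_k}=v(s)+J_1g^{(1)}(s)+J_2g^{(2)}(s),\qquad v=-\sum_k\frac{2^{-n(k)}}{D_k}.$$

Suppose that $\omega(s_1)$ is Diophantine. By solving two cohomological equations, we find an analytic function $S=S_0(\theta,J)+(s-s_1)S_1(\theta,J)$ such that $\langle\omega(s),\partial_\theta S\rangle$ equals the zero-mean part of $\operatorname{Re}(f\bar w)$, up to $O((s-s_1)^2)$. The time-one map of $S$ transforms $H\circ\phi$ into $N+O((s-s_1)^2)$, where
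$$N=\gamma s+v(s)+\langle\omega(s),r\rangle+\beta(s)|z|^2+J_1g^{(1)}(s)+J_2g^{(2)}(s).$$

So on the invariant hypersurface $\{s=s_1\}$, the flow of $H$ is conjugate to that of $N$. The conjugacy is the restriction of a smooth symplectic map, and it is analytic on the hypersurface. The flow of $N$ is linear on the tori where $r$, $J$ and $|z|$ are constant, with frequency
$$\big(\partial_sN,\ \omega(s_1),\ g^{(1)}(s_1),\ g^{(2)}(s_1),\ \beta(s_1)\big).$$

For $s_1=0$, $r=0$, $J=0$ and $|z|=1$, this frequency is $(\gamma+v'(0),\omega(0),\alpha_1,\alpha_2,\beta_0)$. It is Diophantine for almost every $\gamma$. Fix such a $\gamma$. Then $H$ has a Diophantine KAM torus.

For $s_1\ne0$, the first entry of $\omega(s_1)$ is 1 and one of the $g^{(j)}(s_1)$ is rational. So every orbit closure in $\{s=s_1\}$ is a torus of dimension at most 11.

Since $s$ is a first integral, an invariant 12-torus with a dense orbit lies in a level set $\{s=s_1\}$. By the above, either $s_1=0$ or $\omega(s_1)$ is not Diophantine. The union of these level sets has measure zero.

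For $d>12$, add $d-12$ uncoupled action–angle pairs with constant frequencies, chosen so that the full frequency of the torus at $s=0$ remains Diophantine. ∎
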